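\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\MB}{\cM_{\rm B}}
\newcommand{\MdR}{\cM_{\rm dR}}
\newcommand{\MDol}{\cM_{\rm Dol}}
\newcommand{\MHod}{\cM_{\rm Hod}}
\newcommand{\Mirr}{\cM^{\rm irr}}
\newcommand{\GL}{\mathrm{GL}}
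\newcommand{\delbar}{\bar\partial}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}

\begin{document}

\begin{center}
{\LARGE\bf Bi-algebraic families of local systems\\[2mm] and Higgs bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract}\\
We prove that a subvariety of the moduli space of local systems on a smooth complex projective variety which is algebraic on both sides of the Riemann--Hilbert correspondence is also algebraic in the moduli space of Higgs bundles. In rank one this is a theorem of Simpson. On a curve, such a subvariety is hyperk\"ahler and totally geodesic along its irreducible locus. The proof exhibits it as a component of a jump locus of a holonomic $\cD$-module.
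\end{quote}

\tableofcontents

\section{Introduction}

\subsection{Local systems and their three algebraic structures}

Let $X$ be a connected smooth complex projective variety and $G$ a complex reductive group. Semisimple $G$-local systems on $X$ are the points of three varieties \cite{Sim94}: the character variety $\MB$, the moduli space $\MdR$ of flat connections, and the moduli space $\MDol$ of semistable Higgs bundles with vanishing rational Chern classes. The Riemann--Hilbert correspondence $\MdR\to\MB$ is biholomorphic but in general not algebraic. The non-abelian Hodge correspondence $\MdR\to\MDol$ is a homeomorphism, and in general not holomorphic. We write $\cM(X,G)$ for the common topological space, and call a subset \emph{bi-algebraic} if it is Zariski closed in both $\MB$ and $\MdR$. Is every bi-algebraic subset Zariski closed in $\MDol$?

For $G=\CC^\times$ the answer is yes. Simpson \cite[Theorem 3.1(c)]{Sim93} proved that an irreducible bi-algebraic subset is a translate of a \emph{triple torus}, a connected subgroup that is algebraic in all three structures. Oswal \cite{Osw24} gave an o-minimal proof, and Pila and Tsimerman \cite{PT26} have recently proved a corresponding Ax--Schanuel theorem. These arguments depend on the group structure of the moduli space.

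In higher rank the question lies behind the theory of absolute sets. Simpson's definition \cite{Sim93} imposes a condition on the Dolbeault side, while the definition of Budur and Wang \cite{BW20} does without it. Compatibility with twistor geometry has been established for loci built by functorial operations, see for instance \cite{BBT24}. One should not expect all examples to be visibly of that kind: in the parabolic setting, Lam \cite{Lam26} conjectures that certain exceptional objects of Teichm\"uller dynamics give new subvarieties that are algebraic in all three structures. To our knowledge the question has been open in every rank greater than one. We answer it without classifying the bi-algebraic subsets.

\subsection{Jump loci of $\cD$-modules}

The essential case is that of a curve $C$ of genus $g\geq2$ and $G=\GL_n$. Let $\Mirr\subset\cM=\cM(C,\GL_n)$ be the locus of irreducible connections. Write $N=m+m'$ and let $\pr:C^N\to C^m$ be the projection to the first $m$ factors. For a coherent algebraic $\cD$-module $H$ on $C^N$ and $\sigma\in\Mirr$, set
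\begin{equation}\label{eq:T}
T^j_\sigma(H)=R^j\pr_*\DR_{C^N/C^m}\big(H\otimes(\OO_{C^m}\boxtimes(\sigma^\vee)^{\boxtimes m'})\big),
\end{equation}
with the relative de Rham complex placed in degrees $0,\dots,m'$. This is a coherent $\cD$-module on $C^m$. We say that $H$ \emph{detects} $\sigma$ if the simple module $\sigma^{\boxtimes m}$ is a subquotient of some $T^j_\sigma(H)$. The \emph{jump locus} $\cJ(H)\subset\Mirr$ is the set of connections detected by $H$.

\subsection{Main results}

Our first theorem produces a $\cD$-module from a bi-algebraic subvariety.

\medskip
\noindent\textbf{Theorem \ref{thm:jump}} \textit{Let $Z\subset\cM$ be an irreducible bi-algebraic subset that meets $\Mirr$. Then there are $m,m'$ and a semisimple holonomic $\cD$-module $H$ on $C^{m+m'}$ such that $Z$ is an irreducible component of the closure of $\cJ(H)$.}
\medskip

The twistor $\cD$-modules of Sabbah and Mochizuki transport such jump loci to the Dolbeault side, as in Schnell's work on abelian varieties \cite{Sch15}. This gives

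\medskip
\noindent\textbf{Theorem \ref{thm:curve}} \textit{Such a subset $Z$ is Zariski closed in $\MDol$. The smooth locus of $Z\cap\Mirr$ is a totally geodesic hyperk\"ahler submanifold for the Hitchin metric.}
\medskip

Here is how $H$ is found. Degenerating a connection $\nabla$ through the $\lambda$-connections $\lambda\nabla$ takes $Z$ to a limit $Z_0\subset\MDol$. Let $k$ be the dimension of the image of $Z_0$ in the Hitchin base. A transcendence estimate shows that $2k\leq\dim Z$. An application of Stokes' theorem gives the opposite inequality, and its equality case shows that $Z_0$ is generically fibred in abelian varieties. We then modify the universal connection at $\lambda=0$ so that it becomes homogeneous along these fibres. The module $H$ is the holonomic part of the direct image, along $Z$, of a large external power of the universal connection. Reduction modulo $p$ shows that the non-holonomic part does not detect the generic point of $Z$, and that $H$ detects no larger subvariety. The spectral curves that occur may be singular, reducible or non-reduced.

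The transform \eqref{eq:T} is modelled on the geometric Rankin--Selberg method \cite{Lys02}. Our use of supports in characteristic $p$ follows Kontsevich \cite{Kon09} and Bitoun \cite{Bit19}.

\subsection{Generalizations}

The restrictions on the variety, the group and the connections can all be removed.

\medskip
\noindent\textbf{Theorem \ref{thm:general}} \textit{For every connected smooth complex projective variety $X$ and every complex reductive group $G$, every bi-algebraic subset of $\cM(X,G)$ is Zariski closed in $\MDol$.}
\medskip

We also show that bi-algebraicity is preserved when a subvariety of $\MdR(X,\GL_n)$ is conjugated by a field automorphism of $\CC$ (Corollary \ref{cor:galois}).

\medskip
\noindent\textbf{Structure:} Section \ref{sec:background} collects background. The two inequalities are proved in Sections \ref{sec:growth} and \ref{sec:limit}. Section \ref{sec:model} constructs a good model of the degeneration, and Section \ref{sec:Dmod} constructs $H$. The general case is treated in Section \ref{sec:general}. Appendix \ref{app} contains the facts we need about homogeneous bundles.

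\section{Moduli spaces and twistor modules}\label{sec:background}

Until Section \ref{sec:general} we fix the curve $C$, the rank $n$ and a point $x_0\in C$. The Zariski and Euclidean closures of a constructible set agree, and so do algebraic and analytic irreducible components. Hence the closure of a set that is constructible in both $\MB$ and $\MdR$ is bi-algebraic, and so are its irreducible components.

\subsection{The Hodge moduli space}

We use the following results of Simpson \cite{Sim94,Sim97}. Semistable $\lambda$-connections of rank $n$ and degree zero with a frame at $x_0$ have a fine moduli scheme $\cR_{\rm Hod}$. It has a quasi-projective good quotient $q:\cR_{\rm Hod}\to\MHod$ by $\GL_n$. The function $\lambda:\MHod\to\mathbb A^1$ has zero fibre $\MDol$, whose complement is identified with $\Gm\times\MdR$ by $(\lambda,\nabla)\mapsto\lambda\nabla$. The limit of $\lambda\nabla$ as $\lambda\to0$ exists in $\MHod$. The Riemann--Hilbert correspondence lifts to a biholomorphism $\cR_{\rm dR}\simeq\cR_{\rm B}$ of framed moduli spaces. The Hitchin map
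\[
h:\MDol\to\cB=\bigoplus_{j=1}^nH^0(C,K_C^j),\qquad (E,\phi)\mapsto\big(\tfrac1j\tr\phi^j\big)_j,
\]
is proper. Finally, the GIT polarization of $\MDol$ pulls back, on the base of a family $E$, to a positive multiple of the class $-\int_C\ch_2(E)$.

\begin{deff}
For an irreducible closed subvariety $Z\subset\MdR$, let $\cZ$ be the closure of $\Gm\times Z$ in $\MHod$ and let $Z_0=\cZ\cap\MDol$. We set $k(Z)=\dim h(Z_0)$.
\end{deff}

The set $Z_0$ is non-empty and of pure dimension $\dim Z$. It may consist of strictly semistable points, so we need a substitute for a universal family.

\begin{lem}\label{lem:family}
Suppose that $Z$ meets $\Mirr$, and let $\cZ'\to\cZ$ be finite and surjective with $\cZ'$ irreducible. There are a smooth variety $\cY$ and a projective, generically finite surjection $\cY\to\cZ'$ such that $\cY\to\MHod$ is induced by a family of semistable $\lambda$-connections, and the divisor $\sum m_jY_j$ of $\lambda$ has simple normal crossing support.
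\end{lem}

\begin{proof}
Polarize the flag variety $\mathrm{Fl}_n$ by a regular dominant weight $(a_1,\dots,a_n)$ with sum zero and no vanishing proper subsum. Take the GIT quotient of $\cR_{\rm Hod}\times\mathrm{Fl}_n$ relative to $\MHod$. It is projective over $\MHod$, and is a flag bundle over $\Gm\times\Mirr$. The stabilizer of a point is the group of units of the algebra of flag-preserving endomorphisms. At a semistable point this algebra has no non-trivial idempotent, since the resulting one-parameter subgroup would act on the polarization by a proper subsum. Closed orbits have reductive stabilizers, which are therefore scalar. So $\mathrm{PGL}_n$ acts freely on the semistable locus, and the universal bundle, twisted by the inverse of the first line of the flag, descends to the quotient. Pull the quotient back to $\cZ'$, choose an irreducible closed subvariety that is generically finite and dominant over $\cZ'$, and resolve it.
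\end{proof}

\subsection{Spectral curves}\label{sec:spectral}

For $b\in\cB$ let $S_b\subset T^*C$ be the spectral curve, with its scheme structure. Let $\nu:S\to S_b$ be the normalization of its reduction, and $\pi:S\to C$ the projection. The curve $S$ may be disconnected. We write $r$ for the locally constant function on $S$ given by the multiplicities of $S_b$, and $\eta$ for the tautological one-form. The map
\begin{equation}\label{eq:iota}
\iota:H^0(S,K_S)\to\cB,\qquad\omega\mapsto\big(\pi_*(r\eta^{j-1}\omega)\big)_{j=1}^n,
\end{equation}
is injective by the Vandermonde determinant. We give $H^0(S,K_S)$ the inner product $i\int_Sr\,\omega\wedge\bar\omega'$.

Higgs bundles over $b$ are sheaves on $S_b$. The group $P=\Pic^0(S_b)$ acts by tensor product on the stack of semistable ones, and on its projective moduli space $h^{-1}(b)$. Pullback $p\mapsto\bar p$ is a surjection of $P$ onto the abelian variety $\bar P=\Pic^0(S)$, and its kernel $P'$ is a connected linear group \cite[\S9.2]{BLR90}.

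\subsection{Twistor $\cD$-modules}

Let $V$ be a smooth projective variety. Twistor $\cD$-modules have underlying modules over the sheaf of algebras on $V\times\CC_\lambda$ generated by functions and by $\lambda$ times the vector fields on $V$. Call such a module \emph{pure} if it underlies a polarizable, purely imaginary, wild pure twistor $\cD$-module.

\begin{thm}[Sabbah, Mochizuki]\label{thm:twistor}
\begin{enumerate}
\item[(a)] The restrictions to $\lambda=1$ of the pure modules are exactly the semisimple holonomic $\cD_V$-modules.
\item[(b)] A pure module is flat over $\CC_\lambda$, and its restriction to $\lambda=0$ is a coherent algebraic sheaf on $T^*V$.
\item[(c)] The cohomology modules of the direct image of a pure module under a morphism of smooth projective varieties are pure.
\end{enumerate}
\end{thm}

See \cite{Sab05} and \cite[Chapters 17--19]{Moc11}, and also \cite[\S6]{Kra16} for the passage to $T^*V$. A harmonic bundle on $V$ defines a pure module which is locally free over $\OO$, and which restricts to the flat bundle at $\lambda=1$ and to the Higgs bundle at $\lambda=0$. Tensoring with it preserves purity. Indeed, purity and polarizability are defined inductively by nearby cycles, these commute with tensoring by a smooth twistor structure, and a tensor product of polarized pure twistor structures on a point is polarized and pure.

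\section{Growth of holomorphic sections}\label{sec:growth}

In this section we bound $k(Z)$ using the Betti algebraic structure. The letter $c$ denotes large constants that may change from line to line.

\subsection{Dependence on the monodromy}

Fix a line bundle $\OO_C(1)$ such that $E(1)$ is globally generated and has no $H^1$ for every semistable $\lambda$-connection $E$ of rank $n$ and degree zero. Write $C$ as a quotient of the unit disc $\mathbb D$ and trivialize the pullback of $\OO_C(1)$. If $E$ is flat with monodromy $\rho$, sections of $E(1)$ are holomorphic maps $f:\mathbb D\to\CC^n$ with
\begin{equation}\label{eq:automorphy}
f(\gamma x)=j_\gamma(x)\rho(\gamma)f(x),\qquad\gamma\in\pi_1(C),
\end{equation}
for a fixed factor of automorphy $j_\gamma$. Choose radii $r_0<r_1<r_2<1$ such that the disc $\mathbb D_{r_0}$ surjects onto $C$.

\begin{lem}\label{lem:sections}
Let $\rho_v$ be an algebraic family of representations over a smooth irreducible closed subvariety $V$ of an affine space, and put $u(v)=\log(3+|v|)$. There is a matrix $s_v(x)$, holomorphic on $V\times\mathbb D_{r_0}$, with
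\[
|s_v(x)|\leq e^{c\,u(v)^2},
\]
whose columns are sections of $E_v(1)$. They span $H^0(C,E_v(1))$ for $v$ outside a proper analytic subset.
\end{lem}

\begin{proof}
We use a Fredholm determinant, estimated as for dynamical zeta functions \cite{GLZ04}. Cut the circle $|w|=r_2$ into finitely many closed arcs $I_a$ such that $\gamma_a^{-1}I_a\subset\mathbb D_{r_0}$ for suitable $\gamma_a$. On the Hardy space $H^2(\mathbb D_{r_1})^n$ define
\[
L_vf(x)=\frac1{2\pi i}\sum_a\int_{I_a}j_{\gamma_a}(\gamma_a^{-1}w)\,\rho_v(\gamma_a)f(\gamma_a^{-1}w)\frac{dw}{w-x}.
\]
Sections of $E_v(1)$ are fixed by $L_v$, by Cauchy's formula. The standard orthonormal monomials of degree $j$ are sent to vectors of norm at most $e^{cu}(r_0/r_1)^j$.

Choose an operator $\Pi$ of finite rank such that $1-L_v+\Pi$ is invertible for some $v$. The $j$-th singular value of $L_v-\Pi$ is at most $e^{cu-j/c}$. The operator $\det(1-L_v+\Pi)\,(1-L_v+\Pi)^{-1}$ extends holomorphically to $V$, and by \cite[Theorem V.5.1]{GK69} its norm is at most
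\[
\prod_j\big(1+e^{cu-j/c}\big)\leq e^{c'u^2}.
\]
Apply it to a basis of the image of $\Pi$. We obtain finitely many functions $f_{i,v}$ whose span contains all sections whenever the determinant is non-zero.

A linear combination of the $f_{i,v}$ is a section exactly when it satisfies \eqref{eq:automorphy} for all $x,\gamma x\in\mathbb D_{r_1}$. These are linear equations whose coefficients lie in the integral domain of holomorphic functions on $V$ of growth $e^{O(u^2)}$. Cramer's rule gives solutions over this ring which span all solutions wherever a certain non-zero minor does not vanish. The corresponding combinations are the columns of $s_v$.
\end{proof}

\subsection{A transcendence estimate}

The next proof is a dimension count in the manner of Siegel \cite{Sie55}.

\begin{prop}\label{prop:upper}
Every irreducible bi-algebraic subset $Z\subset\cM$ satisfies $2k(Z)\leq\dim Z$.
\end{prop}

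\begin{proof}
Put $d=\dim Z$ and $k=k(Z)$. It is enough to prove, in all ranks, that
\begin{equation}\label{eq:weak}
k\leq d/2+1.
\end{equation}
Indeed, the closure of the set of direct sums of $l$ elements of $Z$ is irreducible and bi-algebraic of dimension at most $ld$. Its limit contains all direct sums of $l$ elements of $Z_0$, because the fibre powers of $\cZ$ are flat over $\mathbb A^1$. Multiplication of characteristic polynomials has finite fibres, so \eqref{eq:weak} gives $lk\leq ld/2+1$ for all $l$. We now suppose that \eqref{eq:weak} fails.

\emph{Two families.} Consider the framed semisimple local systems with class in $Z$. They form a constructible set in both $\cR_{\rm B}$ and $\cR_{\rm dR}$. Let $\hat Z$ be an irreducible component of its closure that dominates $Z$. On a dense invariant open subset of $\hat Z$ the fibres of $\hat Z\to Z$ are single orbits. In this open set choose a smooth irreducible affine Betti subvariety $V$ of dimension $d$, finite over a dense open subset of $Z$, such that $\GL_n\times V\to\hat Z$ is smooth.

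Apply Lemma \ref{lem:sections} to $V$. Choose also a finite map $V\to\CC^d$, and regular functions $g_a$ forming a basis of $\CC(V)$ over the function field of $\CC^d$. Let $V^\circ\subset V$ be the set where the columns of $s_v$ span and the discriminant of the $g_a$ is non-zero.

The closure of $\Gm\times\hat Z$ in $\cR_{\rm Hod}$ is closed and invariant, so it surjects onto $\cZ$. A chart on its normalization, at a general point of a suitable component of the zero fibre, gives a holomorphic family $(E_{t,y},\nabla)$ over a polydisc, with $\lambda$ a power of $t$, such that $y\mapsto h(E_{0,y},\phi_y)$ has rank $k$. After moving and shrinking the polydisc we find points $x_1,\dots,x_k\in\mathbb D_{r_0}$ and holomorphic eigenvalues $\mu_i(y)$ of $\phi_y(x_i)$ such that $\mu=(\mu_1,\dots,\mu_k)$ is a submersion.

The set of $(t,y)$ with $t\neq0$ whose monodromy lies in $\GL_n\cdot V^\circ$ is open. For general $y$ it omits only countably many $t$. So it contains a set $\{|t|=\epsilon\}\times\Delta$, where $\Delta$ is a small closed ball. As $\GL_n\times V\to\hat Z$ is open, the monodromies on this set are bounded conjugates of $\rho_v$, with $v$ in a compact set $V_1\subset V^\circ$.

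\emph{Two estimates.} Let $Q$ be a homogeneous polynomial of degree $m$ in $k$ variables, and let $\|Q\|$ be the sum of the absolute values of its coefficients. Define the matrix-valued function
\[
F_Q(v)=Q(\partial_1,\dots,\partial_k)\big[s_v(x_1)\otimes\dots\otimes s_v(x_k)\big],
\]
where $\partial_i$ differentiates the $i$-th factor. Cauchy's inequalities give
\begin{equation}\label{eq:above}
|F_Q(v)|\leq\|Q\|\,(cm)^me^{c\,u(v)^2}.
\end{equation}
We claim that also
\begin{equation}\label{eq:below}
\sup_{V_1}|F_Q|\geq c^{-m}\|Q\|.
\end{equation}
Let $\tau$ be a matrix whose columns are a basis of $H^0(C,E_{t,y}(1))$, holomorphic in $(t,y)$. In holomorphic frames,
\[
G_Q(t,y)=Q(\nabla_1,\dots,\nabla_k)\big[\tau(x_1)\otimes\dots\otimes\tau(x_k)\big]
\]
is holomorphic across $t=0$. In flat frames $\nabla=\lambda\partial$. On $\{|t|=\epsilon\}\times\Delta$ the two kinds of frames are uniformly comparable, and the columns of $\tau$ are bounded combinations of those of $s_v$. So $|G_Q|\leq c^m\sup_{V_1}|F_Q|$ there, and the maximum principle extends this bound to $t=0$. At $t=0$ the operator $Q(\nabla_1,\dots,\nabla_k)$ is linear over functions and has $Q(\mu(y))$ as an eigenvalue. Each $\tau(x_i)$ is surjective, so $|G_Q(0,y)|\geq c^{-1}|Q(\mu(y))|$. Finally $\mu(\Delta)$ contains a ball, on which the supremum of $|Q|$ is at least $c^{-m}\|Q\|$. This proves \eqref{eq:below}.

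\emph{The count.} Put $T=\lceil\sqrt m\log m\rceil$. The traces of the $g_aF_Q$ along $V\to\CC^d$ are entire functions. Requiring all of them to vanish to order $T$ at the origin imposes $O(T^d)$ linear conditions on a space of dimension $\binom{m+k-1}{k-1}$. Since $k-1>d/2$, there is a solution $Q\neq0$ for large $m$. On $V_1$ the function $F_Q$ is bounded by a constant times these traces. The Schwarz lemma on the ball of radius $e^R$, together with \eqref{eq:above} and \eqref{eq:below}, gives
\[
c^{-m}\leq(cm)^m\,c^T\,e^{cR^2-RT}.
\]
For $R=T/2c$ the last factor is at most $\exp(-m(\log m)^2/4c)$. This is a contradiction for large $m$.
\end{proof}

\section{Limits of families of flat connections}\label{sec:limit}

This section uses only the de Rham algebraic structure.

\subsection{Families with a fixed spectral curve}

Let $(E,\phi)$ be a family of semistable Higgs bundles of degree zero over a connected smooth projective variety $F$, all with the same invariant $b$. We use the notation of Section \ref{sec:spectral}. Let $R$ be the Chern curvature of a hermitian metric on $E$, and define forms on $F$ by
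\begin{equation}\label{eq:forms}
\theta=\int_C\tr(\phi\wedge R),\qquad\Theta=\frac12\int_C\tr(R\wedge R).
\end{equation}
The class of $\Theta$ is $-4\pi^2\int_C\ch_2(E)$.

By d\'evissage, the class of $E$ in the Grothendieck group of coherent sheaves on $S_b\times F$ is $\nu_*\xi$, for a class $\xi$ of rank $r$ on $S\times F$. Let $\delta\in H^1(S)\otimes H^1(F)$ be the K\"unneth component of $c_1(\xi)$. It does not depend on $\xi$, since $\xi$ is determined away from finitely many points of $S$. Given an orthonormal basis $(\omega_a)$ of $H^0(S,K_S)$, define holomorphic one-forms $\beta_a$ on $F$ by
\[
-2\pi i\,\delta=r\sum_a[\beta_a\wedge\bar\omega_a-\bar\beta_a\wedge\omega_a].
\]
Put $\Theta_{\rm ab}=i\sum_a\beta_a\wedge\bar\beta_a$. Its class is $-4\pi^2\int_S\delta^2/2r$.

Let $x\in C$ be a general point with a local coordinate. Write $\phi=\phi_x\,dx$, and let $R_x\wedge dx$ be the part of $R$ that contains $dx$. To the linear function $f=\frac1j\tr\phi_x^j$ on $\cB$ we attach the $(0,1)$-form $\gamma_f=\tr(\phi_x^{j-1}R_x)$ on $\{x\}\times F$. Every linear function $f$ on $\cB$ is a combination of such evaluations. We choose one such expression and define $\gamma_f$ by linearity.

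\begin{lem}\label{lem:classes}
We have $[\theta]=-2\pi i\int_S[\eta]\cup\delta$, and $[\gamma_f]=-\sum_af(\iota\omega_a)[\bar\beta_a]$ in $H^1(F,\OO_F)$.
\end{lem}

\begin{proof}
Both left-hand sides are obtained from components of the classes
\[
\tr(\phi^j\circ\mathrm{At}(E))\in H^1(C\times F,\Omega^1_{C\times F}\otimes K_C^j),
\]
where the Atiyah class $\mathrm{At}(E)$ is represented by $R$. These classes are defined for all coherent sheaves on $S_b\times F$, regarded as perfect complexes on $C\times F$. They are additive in exact sequences, by additivity of filtered traces \cite[V.3.7]{Ill71}. So we may replace $E$ by $\pi_*\mathcal V$, where $\mathcal V$ is a vector bundle on $S\times F$ and $\phi$ acts by $\eta$. The Atiyah class of $\pi_*\mathcal V$ in the directions of $F$ is the direct image of that of $\mathcal V$, which gives the first formula. Near $x$ the cover $\pi$ is trivial, and summing over its sheets gives the second.
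\end{proof}

The next lemma is an inequality of Bogomolov type, together with its equality case. We regard an orbit of $P$ as a commutative algebraic group by choosing a point in it.

\begin{lem}\label{lem:orbit}
The class $[\Theta-\Theta_{\rm ab}]$ is nef. If it is numerically trivial, then the image of $F$ in $h^{-1}(b)$ lies in one orbit of $P$, and generates an abelian variety in it whose invariant one-forms pull back injectively into the span of the $\beta_a$.
\end{lem}

\begin{proof}
After passing to a finite \'etale cover of $F$, the class $\delta/r$ comes from a morphism $a:F\to\bar P$. Let
\[
\cT=\{(p,y)\in P\times F:\bar p=-a(y)\}.
\]
This is a $P'$-torsor over $F$. The line bundles associated with characters of $P'$ are pulled back from $\Pic^0(\bar P)$. Hence $H^2(F,\mathbb R)\to H^2(\cT,\mathbb R)$ is injective, and every vector bundle associated with $\cT$ is numerically flat.

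A Poincar\'e bundle on $S_b\times P$, normalized at a point, gives a family $E'_{p,y}=E_y\otimes p$ over $\cT$, and so a $P'$-equivariant map $\chi:\cT\to h^{-1}(b)$. Since $S_b$ is connected, the pullback of this Poincar\'e bundle to $S\times\cT$ has first Chern class exactly $-\delta/r$. The projection formula and Grothendieck--Riemann--Roch give
\[
\int_C\ch_2(E')=\int_C\ch_2(E)+\int_S\Big(-\frac{\delta^2}r+\frac r2\cdot\frac{\delta^2}{r^2}\Big)=-\frac1{4\pi^2}[\Theta-\Theta_{\rm ab}]
\]
in $H^2(\cT,\mathbb R)$.

Lift $\chi$ to the normalization $V$ of the closure of its image. A power $L$ of the GIT polarization is very ample and $P'$-linearized on $V$ \cite{Sum74}. Then $\chi^*L$ descends to a line bundle $L'$ on $F$, whose class is a positive multiple of $[\Theta-\Theta_{\rm ab}]$. Evaluation descends to a surjection
\begin{equation}\label{eq:eval}
\cT\times^{P'}H^0(V,L)\longrightarrow L'.
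\end{equation}
The source is numerically flat, so $L'$ is nef.

Suppose that $L'$ is numerically trivial. Then \eqref{eq:eval} is a morphism in the Tannakian category of numerically flat bundles \cite{Sim92,Lan11}. The fibre functors at any two points $y,y'$ are isomorphic on the subcategory generated by $L'$ and the bundles associated with $\cT$. An isomorphism between them gives an isomorphism of torsors $\cT_y\simeq\cT_{y'}$ compatible with \eqref{eq:eval}. Since $L$ is very ample, $\chi(\cT_y)=\chi(\cT_{y'})$. Thus $\chi(\cT)$ is a single $P'$-orbit.

It follows that $F$ maps into one $P$-orbit $O$, and that the composite $F\to O\to O/P'$ is induced by $a$, up to translation. The image of $F$ is complete, so after translation it generates an abelian subvariety of $O$. This subvariety maps to $O/P'$ with finite kernel, because $P'$ is affine. Its invariant forms therefore come from $O/P'$, and pull back into $a^*H^0(\bar P,\Omega^1)$, which is the span of the $\beta_a$. The pullback is injective because the image of $F$ generates.
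\end{proof}

\subsection{An identity from Stokes' theorem}

Let $Z\subset\MdR$ be an irreducible closed subvariety of dimension $d>0$ that meets $\Mirr$. Put $k=k(Z)$ and fix a $k$-dimensional component $B$ of $h(Z_0)$. Take $\cY$ and its family $(E,\nabla)$ from Lemma \ref{lem:family}, and write $\cY_\lambda$ for the fibres of $\lambda$.

Choose a hermitian metric on $E$ over $C\times\cY$, with Chern connection $D$ and curvature $R$. Let $\phi=\nabla-\lambda D_C^{1,0}$. This is a smooth endomorphism-valued form that restricts to the Higgs field on $\cY_0$. With it we define $\theta$, $\Theta$, $f$ and $\gamma_f$ on all of $\cY$ by the formulas above. In a holomorphic frame write $\nabla_{\partial_x}=\lambda\partial_x+A_x$ and $D=d+\Gamma$. Then $\phi_x=A_x-\lambda\Gamma_x$ and $R=\delbar\Gamma$, so $\delbar\phi_x=-\lambda R_x$. Consequently
\begin{equation}\label{eq:dbar}
\delbar\theta=-\lambda\Theta,\qquad\delbar f=-\lambda\gamma_f.
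\end{equation}
In particular the $(1,0)$-form $\theta$ is holomorphic on each component $Y_j$ of $\cY_0$. We put $\Omega_0=d\theta|_{Y_j}$.

For $\lambda\neq0$ the connection $D+\phi/\lambda$ on $C\times\cY_\lambda$ restricts to the given flat connection on each copy of $C$. Its curvature is $R+D\phi/\lambda$, and
\[
\frac12\int_C\tr(R+D\phi/\lambda)^2=\Theta+\lambda^{-1}d\theta=\lambda^{-1}\partial\theta.
\]
By flatness along $C$, the left side is the cup product of Kodaira--Spencer classes. Thus
\begin{equation}\label{eq:goldman}
\partial\theta|_{\cY_\lambda}=\lambda\Omega
\end{equation}
over $\Mirr$, where $\Omega$ is the suitably normalized Atiyah--Bott--Goldman form. Being a cup product, $\Omega$ is algebraic on both the Betti and the de Rham side.

\begin{prop}\label{prop:lower}
We have $d\leq2k$. If $d=2k$, then the following hold for general $b\in B$.
\begin{enumerate}
\item[(a)] Every irreducible component $\bar F$ of $Z_0\cap h^{-1}(b)$ is an abelian variety of dimension $k$, and is an orbit of a connected algebraic subgroup of $P$.
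\item[(b)] Let $F$ be a connected component of the fibre of some $Y_j$ over $b$, with image $\bar F$ of dimension $k$. Then $\Omega_0|_F=0$, and contraction with $\Omega_0$ identifies $T_bB$ with the pullback of $H^0(\bar F,\Omega^1)$. In particular $\Omega_0$ is non-degenerate at a general point of $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $e=d-k$. We may assume $e\geq1$. Choose $b$ general. Near $b$, the set $h(Z_0)$ equals $B$ and is smooth, each $Y_j$ that has a point over $b$ is smooth and proper over $B$, and the curves $S$ and the classes $\xi$ vary in smooth families. Let $F$ run over the connected components of the fibres of the $Y_j$ over $b$, and write $m_F=m_j$. Each $F$ has dimension $e$.

\emph{Adapted coordinates.} The form $\theta|_F$ is holomorphic, hence closed, so $\Omega_0|_F=0$. For $w\in T_bB$, contraction of $\Omega_0$ with a lift of $w$ therefore gives a holomorphic one-form $\alpha_w$ on $F$. It represents the Gauss--Manin derivative of $[\theta|_F]$ along $w$. In the same way the derivative of $[\eta]$ is represented by a holomorphic form $\dot\eta_w$ on $S$. Differentiating $b=(\frac1j\pi_*(r\eta^j))_j$ over a general point of $C$ gives $\iota(\dot\eta_w)=w$. The class $\delta$ is integral, hence flat, so Lemma \ref{lem:classes} gives $[\alpha_w]=-2\pi i\int_S[\dot\eta_w]\cup\delta$.

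Choose the orthonormal basis so that $\iota\omega_1,\dots,\iota\omega_k$ span $T_bB$. Choose linear functions $f_1,\dots,f_k$ on $\cB$ with $f_a(\iota\omega_{a'})$ equal to $1$ for $a'=a$ and to $0$ for all other $a'$. They are coordinates on $B$ near $b$. Write $\alpha_a$ for the form attached to $\partial/\partial f_a$, and $\gamma_a=\gamma_{f_a}$. On every $F$ we obtain
\begin{equation}\label{eq:adapted}
\alpha_a=i\beta_a,\qquad[\gamma_a]=-[\bar\beta_a]\qquad(1\leq a\leq k).
\end{equation}

\emph{The identity.} The fibre of $\cY_0$ over $b$ is compact. Choose a relatively compact neighbourhood $W\subset\cY$ of it, so small that $f=(f_1,\dots,f_k)$ does not take the value $f(b)$ on $\partial W\cap\cY_0$. Let $\psi$ be a bump function on $\CC^k$ with small support around $f(b)$, and let $\kappa$ be a Fubini--Study form on $\cY$. For small $\lambda\neq0$ the function $\psi(f)$ has compact support in the manifold $W\cap\cY_\lambda$. Stokes' theorem gives
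\[
\int_{W\cap\cY_\lambda}\psi(f)\,df_1\wedge\dots\wedge df_k\wedge d\bar f_1\wedge\dots\wedge d\bar f_k\wedge d\theta\wedge\kappa^{e-1}=0.
\]
By \eqref{eq:dbar}, $df_a=\partial f_a-\lambda\gamma_a$ and $d\theta=\partial\theta-\lambda\Theta$. A term of type $(d,d)$ either contains $\Theta$ and equally many factors $\gamma$ and $\bar\gamma$, or contains $\partial\theta$ and one more $\gamma$ than $\bar\gamma$. Divide by $-\lambda$ and let $\lambda\to0$. The currents $[\cY_\lambda]$ converge to $\sum m_j[Y_j]$ with locally bounded mass, so the terms containing a $\bar\gamma$ disappear. Abbreviating the two products of differentials by $df$ and $d\bar f$, we are left with
\[
\sum_jm_j\int_{W\cap Y_j}\psi(f)\Big(df\wedge d\bar f\wedge\Theta+\sum_adf_1\wedge\dots\wedge\gamma_a\wedge\dots\wedge df_k\wedge d\bar f\wedge\Omega_0\Big)\wedge\kappa^{e-1}=0,
\]
where $\gamma_a$ replaces $df_a$. Modulo products of two of the $df_a$, we have $\Omega_0=\sum df_a\wedge\alpha_a$. So the bracket equals $df\wedge d\bar f\wedge(\Theta+\sum\alpha_a\wedge\gamma_a)$. Let $\psi$ tend to a delta function and use \eqref{eq:adapted}. The result is
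\begin{equation}\label{eq:stokes}
\sum_Fm_F\int_F\Big((\Theta-\Theta_{\rm ab})+i\sum_{a>k}\beta_a\wedge\bar\beta_a\Big)\wedge\kappa^{e-1}=0.
\end{equation}

\emph{Conclusion.} By Lemma \ref{lem:orbit} every term of \eqref{eq:stokes} is non-negative, so every term vanishes. Hence $\beta_a=0$ for $a>k$, and the nef class $[\Theta-\Theta_{\rm ab}]$ is numerically trivial. By the same lemma, the image of $F$ generates an abelian variety of dimension at most $k$ in a $P$-orbit. Every component $\bar F$ of $Z_0\cap h^{-1}(b)$ has dimension $e$ and is the image of some $F$. So $e\leq k$.

If $e=k$, then $\bar F$ is this abelian variety, and the identity component of its preimage in $P$ acts transitively on it. Its invariant forms pull back onto the span of $\beta_1,\dots,\beta_k$. Now (b) follows from \eqref{eq:adapted}.
\end{proof}

\section{A model at infinity}\label{sec:model}

In this section and the next, $Z$ is an irreducible bi-algebraic subset of dimension $d>0$ that meets $\Mirr$. Propositions \ref{prop:upper} and \ref{prop:lower} give $d=2k$. We keep the component $B$ of $h(Z_0)$.

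\subsection{Smoothness}

Let $U\subset Z\cap\Mirr$ be the set of smooth points at which $\Omega|_Z$ is non-degenerate. It is non-empty by \eqref{eq:goldman} and Proposition \ref{prop:lower}(b). Its complement in $Z$ is bi-algebraic. By Proposition \ref{prop:upper}, each component $Z'$ of the complement has $k(Z')<k$.

Substitute a sufficiently divisible power of $t$ for $\lambda$, and let $\cZ'$ be the normalization of the base change of $\cZ$. Its zero fibre is reduced. Let $B^\circ\subset B$ be a small dense open subset. Remove from $\cZ'$ the preimage of the closure of $\Gm\times(Z\setminus U)$, and the part of the zero fibre that does not lie over $B^\circ$. By the previous paragraph we obtain an open subset $\cU$ whose zero fibre $\cU_0$ is proper over $B^\circ$, and $\cU\setminus\cU_0=\Gm\times U$.

\begin{prop}\label{prop:smooth}
After shrinking $B^\circ$, the maps $t:\cU\to\mathbb A^1$ and $\cU_0\to B^\circ$ are smooth. Each connected component $A$ of a fibre of the second map is an abelian variety, finite and \'etale over one of the orbits $\bar F$.
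\end{prop}

\begin{proof}
We use Hamiltonian flows, as in the study of symplectic singularities \cite{Kal06}. Take $\cY$ over $\cZ'$. The map $\cY\to\cZ'$ is finite over the generic point of each component of $\cU_0$. Near a general point of a divisor $Y_j$ above it, the map has the form $(s,y)\mapsto(t=s^l,y)$, so it is a local isomorphism on fibres. By \eqref{eq:goldman} and Proposition \ref{prop:lower}(b), the relative form $\lambda\Omega$ is regular and non-degenerate outside a subset of $\cU$ of codimension two. Since $\cU$ is normal, its inverse extends to a Poisson bracket on $\OO_\cU$. The function $t$ is central, so the bracket descends to $\cU_0$.

Let $f_1,\dots,f_k$ be \'etale coordinates on $B^\circ$. By Proposition \ref{prop:lower}(b) they Poisson commute generically, hence everywhere on the reduced scheme $\cU_0$. Their Hamiltonian vector fields are therefore tangent to the fibres. An irreducible component of a general fibre maps finitely onto some $\bar F$, and by the same proposition these vector fields map to a basis of invariant vector fields on $\bar F$. They are thus independent at every point of the fibre, and all orbits of their flows in it have dimension $k$.

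The flows preserve the singular locus of $\cU_0$. This locus has dimension less than $2k$, so it meets a general fibre in dimension less than $k$. It therefore misses a general fibre. The assertions follow from generic smoothness and from the description of the vector fields.
\end{proof}

From now on $b\in B^\circ$ is general and $A$ is a component of the fibre over it. By Proposition \ref{prop:lower}(a) there is a connected commutative algebraic group $P_A$ with a surjection $P_A\to A$ and a homomorphism $P_A\to P$ with finite kernel, such that $A\to h^{-1}(b)$ is equivariant.

\subsection{A homogeneous extension of the universal connection}

Choosing an extension of a family of connections across $t=0$ amounts to a gauge transformation depending on a root of $\lambda$, and can change the limiting Higgs bundle. Modifications of this kind are used in \cite{Lan75}, and for nilpotent Higgs fields in \cite{Sch22}. We need one that is homogeneous along $A$, in the sense of Appendix \ref{app}.

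Let $E$ be the universal family on $C\times\cR_{\rm Hod}$, and define
\[
\cA=\big(q_*(E\otimes E_{x_0}^\vee)\big)^{\GL_n}.
\]
This is a coherent sheaf with a $\lambda$-connection on $C\times\MHod$. Its formation commutes with base change, since $q$ is affine and $\GL_n$ is linearly reductive. Over $U$ it is a vector bundle $\cE_U$, whose member at $\sigma$ is isomorphic to $\sigma^{\oplus n}$.

Let $\cA_A$ be the pullback of $\cA$ to $C\times A$. It is a module over $\OO_{S_b}$. An element $p\in P$ takes $E$ to $E\otimes p$, and leaves $E_{x_0}$ unchanged because $p$ is trivial over $x_0$. Hence translation by $p\in P_A$ satisfies
\begin{equation}\label{eq:equiv}
\mathsf t_p^*\cA_A\simeq\cA_A\otimes_{\OO_{S_b}}p.
\end{equation}
In particular, for every effective divisor $\Delta\subset C$ the sheaf $\cA_A|_{\Delta\times A}$ is homogeneous as a sheaf on $A$.

Let $\cE$ be the reflexive hull of the pullback of $\cA$ to $C\times\cU$, with its induced $\lambda$-connection. Let $\cE_A$ be its restriction to $C\times A$.

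\begin{prop}\label{prop:lattice}
The sheaf $\cE$ is locally free along $C\times A$, and its restriction to $\{x\}\times A$ is homogeneous for every $x\in C$. The spectral curve of $\cE_A$ is $nS_b$.
\end{prop}

\begin{proof}
Let $\cE'\subset\cE$ be the image of the pullback of $\cA$. The quotient $\cQ=\cE/\cE'$ is killed by a power of $t$ and is supported in codimension at least two. Let $\cQ_0$ and $\cQ_1$ be the restrictions to $C\times A$ of the kernel and cokernel of $t$ on $\cQ$. Since $b$ is general, generic flatness shows that they have the same Hilbert polynomial and the same support, and that
\[
0\to\cQ_0\to\cE'_A\to\cE_A\to\cQ_1\to0
\]
is exact. Since $\cE$ is reflexive, $\cE_A$ is torsion-free and is locally free outside codimension two. Let $\cI\subset\cE_A$ be the image of the middle map. It is flat over $C$, has rank $n^2$, and is a quotient of $\cA_A$.

On $\{x_0\}\times(\cU\setminus\cU_0)$ the bundle $\cE$ is a bundle of matrix algebras, so its determinant is trivial. Near $A$ the divisor $\cU_0$ is smooth and principal. Thus $\det\cE$ is trivial on $\{x_0\}\times A$, and numerically trivial on every $\{x\}\times A$. For general $x$ we get an inclusion $\cI_x\subset\cE_{A,x}$ of torsion-free sheaves of equal rank, the second of degree zero. By Lemma \ref{lem:homog}(b), $\cI_x$ has degree zero and is homogeneous. The inclusion is then an equality in codimension one, and hence everywhere because $\cI_x$ is locally free. By constancy of the Hilbert polynomial and Lemma \ref{lem:homog}(a), $\cI_x$ is homogeneous for all $x$.

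We have shown that $\cQ_0$ and $\cQ_1$ are sheaves on $\Delta\times A$ for some effective divisor $\Delta$. Regard them as sheaves on $A$. Then $\cQ_1$ is a subsheaf of the homogeneous bundle $\cI(\Delta)/\cI$. Since $\cI$ is flat over $C$, the sheaf $\cQ_0$ is a quotient of the homogeneous bundle
\[
\ker\big(\cA_A|_{\Delta\times A}\to\cI|_{\Delta\times A}\big).
\]
The two Hilbert polynomials agree, so both sheaves are homogeneous by Lemma \ref{lem:homog}(a). For any $x$, all terms but the third in the exact sequence
\[
\mathrm{Tor}_1^{\OO_C}(\cQ_1,\CC_x)\to\cI_x\to\cE_{A,x}\to\cQ_1\otimes_{\OO_C}\CC_x\to0
\]
are now known to be homogeneous. So the third is homogeneous too. It has rank $n^2$, and therefore $\cE$ is locally free along $C\times A$.

For the last assertion pull back to $\cY$. At the generic point of $C\times Y_j$, the bundles $\cE$ and $E\otimes E_{x_0}^\vee$ are two invariant lattices in the same $\lambda$-connection over a discrete valuation ring. They are joined by a chain of invariant lattices in which neighbours satisfy $sL\subset L'\subset L$, where $s$ is a local equation of $Y_j$. The reductions of $L$ and $L'$ are extensions of the same two Higgs modules, so they have the same characteristic polynomial.
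\end{proof}

After shrinking $B^\circ$ again, we may assume that $\cE$ is locally free on $C\times\cU$.

\subsection{Supports of direct images}

For a family $\cE$ on $C\times T$, we write $\cE^{\boxtimes N}$ for the tensor product of its $N$ pullbacks to $C^N\times T$.

\begin{deff}
Let $S$ be a projective curve and $m<N$. An irreducible component of $S^m$ is \emph{$l$-full} if each irreducible component of $S$ occurs at least $l$ times among its factors. A closed subset of $S^N$ is \emph{$l$-thin} if each of its irreducible closed subsets that projects onto an $l$-full component of $S^m$ has dimension at most $N-k$.
\end{deff}

\begin{prop}\label{prop:thin}
There is an integer $l$ such that, for all $m<N$, the derived direct image of $\cE_A^{\boxtimes N}$ along $A$ is supported on an $l$-thin subset of $S_b^N\subset T^*C^N$.
\end{prop}

\begin{proof}
Divide $\cA_A$ by its $\OO_C$-torsion. The result still satisfies \eqref{eq:equiv}, so it is a flat family of homogeneous bundles over $C$. Its Fourier--Mukai transform along $A$ is a sheaf $\hat\cA$ on $S_b\times\hat A$, finite and flat over $C$. The support of $\hat\cA$ is a curve $\Sigma$. Its fibre over $s\in S_b$ consists of the line bundles occurring in the generalized eigenbundle at $s$. The transform of $\cE_A$ is also flat over $C$, and is generically a quotient of $\hat\cA$. So it is supported on $\Sigma$, and $\Sigma$ surjects onto $S_b$.

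Choose one component of $\Sigma$ above each component of $S_b$. We claim that their images, translated to the origin, generate $\hat A$. Translation by $p\in P_A$ transforms into tensor product with a line bundle $\mathcal N_p$ on $\hat A$, which depends only on the image of $p$ in $A\simeq\Pic^0(\hat A)$. By \eqref{eq:equiv}, $\hat\cA\otimes\mathcal N_p\simeq\hat\cA\otimes p$. Pull this back to the normalization of a component of $\Sigma$, divide by torsion, and take determinants. We find that $\mathcal N_p\otimes p^{-1}$ is torsion there, and hence trivial because $P_A$ is connected.

If the claim failed, some non-zero abelian subvariety $A'\subset A$ would give trivial line bundles on all the chosen normalizations. These dominate all components of $S$, so the preimage of $A'$ in $P_A$ would have finite image in $\bar P$. That preimage would be affine and would surject onto $A'$, which is impossible. This proves the claim.

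Let $l$ be $k$ times the number of components of $\Sigma$. Consider a component of $\Sigma^m$ above an $l$-full component of $S_b^m$. Above each component of $S_b$, some component of $\Sigma$ occurs in it at least $k$ times. By the claim, its sum map to $\hat A$ is surjective, with general fibre of dimension $m-k$.

A homogeneous bundle has no cohomology unless $\OO_A$ occurs in it. By base change, the support in question is therefore contained in the image of
\[
\Big\{(s_i,\mathcal L_i)_i\in\Sigma^N:\bigotimes\mathcal L_i\simeq\OO_A\Big\}
\]
under the finite map $\Sigma^N\to S_b^N$. Let $\Gamma$ be an irreducible closed subset of this set that maps onto an $l$-full component of $S_b^m$. Then $\Gamma$ maps onto a component of $\Sigma^m$ of the kind just considered. At a general point of $\Gamma$, the fibre of the projection to the last $N-m$ factors has dimension at most $m-k$. Hence $\dim\Gamma\leq N-k$.
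\end{proof}

\section{A holonomic $\cD$-module}\label{sec:Dmod}

\subsection{The construction}

With $l$ as in Proposition \ref{prop:thin}, set
\[
l'=\max\{nl,\ n^4(2g-2)+1\},\qquad m=nl',\qquad m'=d+1,\qquad N=m+m'.
\]
Choose a projective compactification $j:U\to Y$ of the de Rham variety $U$, with Cartier boundary. Choose an $\OO$-coherent extension of $\cE_U^{\boxtimes N}$ inside $j_*\cE_U^{\boxtimes N}$, and let $\cG$ be the $\cD_{C^N\times Y/Y}$-submodule it generates. Let $K^i$ be the higher direct images of $\cG$ on $C^N$. They are coherent $\cD$-modules because $Y$ is projective.

\begin{lem}\label{lem:detect}
Every $\sigma\in U$ is detected by some $K^i$.
\end{lem}

\begin{proof}
Apply the construction \eqref{eq:T} to $\cG$, without taking cohomology, to get a complex $\mathcal C$ on $C^m\times Y$. Over $U$ it is $\cE_U^{\boxtimes m}\otimes\mathcal L^{\otimes m'}$, where $\mathcal L$ is the perfect complex on $U$ given by the de Rham cohomology of $\cE_U\otimes\sigma^\vee$ along $C$. By Schur's lemma and duality, $\mathcal L$ is a vector bundle in degree one away from $\sigma$. Its top cohomology sheaf is in degree two and is non-zero at $\sigma$.

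So the cohomology of $\tau_{>m'}\mathcal C$ is supported over the disjoint closed sets $\{\sigma\}$ and $Y\setminus U$, and its direct image along $Y$ splits accordingly. In degree $2m'$ the summand at $\sigma$ surjects onto $\sigma^{\boxtimes m}$. The direct image of $\tau_{\leq m'}\mathcal C$ vanishes in degrees above $m'+d$, and $2m'>m'+d$. Hence $\sigma^{\boxtimes m}$ is a quotient of the direct image of $\mathcal C$ in degree $2m'$. This direct image is the limit of a spectral sequence with terms $T^j_\sigma(K^i)$. As $\sigma^{\boxtimes m}$ is simple, it is a subquotient of one of them.
\end{proof}

Let $K^i_{\rm hol}\subset K^i$ be the largest holonomic submodule. We define $H$ to be the direct sum of the simple constituents of all the $K^i_{\rm hol}$, and put $K'=\bigoplus_iK^i/K^i_{\rm hol}$. By the long exact sequences for $T_\sigma^j$, every $\sigma\in U$ is detected by $H$ or by $K'$.

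\subsection{Reduction modulo $p$}

The de Rham objects above are defined over a finitely generated subring $\Lambda\subset\CC$. A \emph{general reduction} is the base change to the algebraic closure $\kk$ of the residue field of a closed point in a sufficiently small dense open subset of $\mathrm{Spec}\,\Lambda$. From now on $p$ is the characteristic of $\kk$. We use differential operators without divided powers. Generic flatness holds for coherent relative $\cD$-modules, by means of good filtrations. So exact sequences and proper direct images commute with general reduction, and Proposition \ref{prop:thin} remains true for our $m$ and $N$.

Let $C'$ be the Frobenius twist of $C$. In characteristic $p$ the algebra $\cD_{C^N}$ is locally free of finite rank over its centre, which is the algebra of functions on $T^*C'^N$ \cite{BMR08}. We write $\supp_p$ for the support over the centre.

A family of $\lambda$-connections of rank $n^2$ has a $p$-curvature, whose characteristic polynomial defines a morphism $h_p$ from the parameter space to the Hitchin base $\cB'$ of $C'$ in rank $n^2$ \cite{LP01}. At $\lambda=0$ the resulting spectral curve is the Frobenius twist of that of the Higgs field. For $\sigma$ of rank $n$ we put $h_p(\sigma)=h_p(\sigma^{\oplus n})$, and write $S_\sigma=\supp_p\sigma$. This curve has at most $n$ irreducible components.

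Compactify $\cB'$ to the projective space $\mathbb P(\kk\oplus\cB')$ by allowing the leading coefficient to vary. Every point $z$ of this space defines a closed subset $S_z\subset T^*C'$ of dimension at most one. Let $z\in\cB'$ and $z'\in\mathbb P(\kk\oplus\cB')$ be points over an algebraically closed extension of $\kk$. We shall use the following observation.
\begin{quote}
$(*)$\ \ If $S_{z'}$ contains $l'$ distinct points of each component of $S_z$, then $S_z\subset S_{z'}$, and $z$ is algebraic over $\kk(z')$.
\end{quote}
Indeed, a component of $S_z$ has intersection number at most $n^4(2g-2)$ with the members of this linear system. Moreover, only finitely many points of $\cB'$ have their curve supported in $S_{z'}$.

\begin{lem}\label{lem:purity}
After general reduction, every component of $\supp_pK'$ has dimension greater than $N$.
\end{lem}

\begin{proof}
Compare \cite{Bit19}. In characteristic zero, $\mathcal Ext^i(K',\cD)$ vanishes for $i>N$ and is holonomic for $i=N$. If the latter were non-zero, biduality would give a non-zero map from its holonomic dual to $K'$, which is impossible. So $K'$ locally has a finite projective resolution of length less than $N$. This survives general reduction, and is then a projective resolution over the centre. By the Auslander--Buchsbaum formula, every component of the support has codimension less than $N$ in $T^*C'^N$.
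\end{proof}

Call a complex point of an irreducible variety \emph{generic} if it is generic over a finitely generated field of definition of all the objects under discussion.

\begin{lem}\label{lem:supp}
Let $W\subset\MdR$ be an irreducible closed subvariety that meets $\Mirr$. After general reduction the following hold.
\begin{enumerate}
\item[(a)] $k(W)\leq\dim h_p(W\cap\Mirr)$.
\item[(b)] If a coherent $\cD$-module $L$ on $C^N$ detects a generic complex point of $W$, then $S_\sigma^m\subset\pr(\supp_pL)$ for a geometric generic point $\sigma$ of $W_\kk$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), reduce the family $\cY$ given by Lemma \ref{lem:family} for $W$. The closure of the image of $(\lambda,h_p)$ is irreducible of dimension $1+\dim h_p(W\cap\Mirr)$. Its divisor $\lambda=0$ contains the image of $h(W_0)$ under a map with finite fibres.

For (b), the generic connection and the subquotient are defined over a finitely generated ring $\Lambda'$ whose spectrum dominates $W_\Lambda$. After localizing $\Lambda'$, generic flatness shows that the subquotient persists at every geometric point. In characteristic $p$ the relative de Rham complex in \eqref{eq:T} computes $R\mathcal Hom_{\cD_{C^{m'}}}(\sigma^{\boxtimes m'},L)$. Its cohomology sheaves are modules over the centre of $\cD_{C^N}$, supported on $\supp_pL\cap(T^*C'^m\times S_\sigma^{m'})$. This set is proper over $T^*C'^m$. Hence $\supp_pT^j_\sigma(L)\subset\pr(\supp_pL)$, and $\supp_p\sigma^{\boxtimes m}=S_\sigma^m$.
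\end{proof}

We now transfer the results of Section \ref{sec:model} from $t=0$ to $U$. Let $B_p$ be the closure of $h_p(U)$ in $\mathbb P(\kk\oplus\cB')$.

\begin{lem}\label{lem:generic}
After general reduction, $B_p$ has dimension $k$, and $h_p:U\to B_p$ is proper over a dense open subset $B_p^\circ$. Let $\cS\subset T^*C'^N\times B_p^\circ$ be the support of $Rh_{p*}\cE_U^{\boxtimes N}$. Then the geometric generic fibre of $\cS\to B_p^\circ$ is $nl$-thin.
\end{lem}

\begin{proof}
The bundle $\cE$ defines $(t,h_p):\cU\to\mathbb A^1\times\cB'$. On $\cU_0$ this is the map to $B^\circ$ followed by a map with finite fibres. So $A$ is, as a set, a proper connected component of a fibre. Extend $(t,h_p)$ to a proper map on a normal variety $\bar\cU\supset\cU$, and let $s:\bar\cU\to V$ be its Stein factorization. Then $A$ is the whole fibre of $s$ over a point $o$. There is an open neighbourhood $V^\circ$ of $o$ whose preimage lies in $\cU$.

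The divisor $t=0$ of $V^\circ$ is the image of an open subset of $\cU_0$, and so has dimension $k$. Thus $\dim V=k+1$. Over $t\neq0$ the map $(t,h_p)$ is the product of the identity of $\Gm$ and $h_p|_U$, up to scaling by $\lambda^p$. It follows that $\dim B_p=k$. The set $V\setminus V^\circ$ does not dominate the image, so $U$ is proper over a dense open subset of $B_p$. Since $V$ is finite over the image, it remains to show that the support $\cS'$ of $Rs_*\cE^{\boxtimes N}$ over $V^\circ$ has $nl$-thin geometric generic fibre.

By Proposition \ref{prop:smooth}, the conormal bundle of $A$ in $\cU$ is an extension of trivial bundles. On every infinitesimal neighbourhood of $A$, therefore, $\cE^{\boxtimes N}$ is a successive extension of copies of $\cE_A^{\boxtimes N}$, compatibly with the $\lambda$-connection. The theorem on formal functions and Proposition \ref{prop:thin} show that the fibre $\cS'_o$ is $l$-thin.

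Let $\Gamma$ be an irreducible closed subset of the geometric generic fibre of $\cS'$ that projects onto an $nl$-full component $\Xi$. Specialize to $o$ along a discrete valuation ring, over whose fraction field $\Gamma$ and the components of the spectral curve are defined. The special spectral curve has at most $n$ components, and each lies in the limit of a generic component. So the limit of $\Xi$, which is the product of the limits of its factors, contains an $l$-full component. By properness, some component of the limit of $\Gamma$ projects onto it. That component lies in $\cS'_o$ and has the same dimension as $\Gamma$. Hence $\dim\Gamma\leq N-k$.
\end{proof}

\subsection{Bi-algebraic subvarieties are jump loci}

\begin{prop}\label{prop:constructible}
For every semisimple holonomic $\cD$-module $L$ on $C^N$, the set $\cJ(L)$ is constructible in both $\MdR$ and $\MDol$.
\end{prop}

\begin{proof}
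Choose a pure module that restricts to $L$ at $\lambda=1$, and let $L_0$ be its restriction to $\lambda=0$. By Theorem \ref{thm:twistor} the modules $T^j_\sigma(L)$ are semisimple. So $\sigma\in\cJ(L)$ exactly when one of the numbers
\begin{equation}\label{eq:mult}
\dim\Hom(\sigma^{\boxtimes m},T^j_\sigma(L))=\dim H^0_{\rm dR}\Big(C^m,R^j\pr_*\DR_{C^N/C^m}\big(L\otimes(\sigma^\vee)^{\boxtimes N}\big)\Big)
\end{equation}
is positive. The right side is obtained by a tensor product and two proper direct images, each followed by taking one cohomology module. Perform these operations on the pure module and the harmonic bundle of $\sigma$. All resulting cohomology modules are pure, hence flat over $\CC_\lambda$. The operations therefore commute with restriction to any value of $\lambda$, and the final result is a vector bundle on $\CC_\lambda$. So \eqref{eq:mult} equals the number computed from $L_0$ and the Higgs bundle of $\sigma$, with Dolbeault complexes in place of de Rham complexes.

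In an algebraic family of connections, or of Higgs bundles, over an integral base, these operations give coherent relative $\cD$-modules, or coherent sheaves on relative cotangent bundles. By generic flatness they commute with base change over a dense open subset. By noetherian induction, \eqref{eq:mult} is a constructible function in both algebraic structures.
\end{proof}

\begin{thm}\label{thm:jump}
Let $Z\subset\cM$ be an irreducible bi-algebraic subset that meets $\Mirr$. Then there are $m,m'$ and a semisimple holonomic $\cD$-module $H$ on $C^{m+m'}$ such that $Z$ is an irreducible component of the closure of $\cJ(H)$.
\end{thm}

\begin{proof}
If $Z$ is a point $\sigma$, take $m=m'=1$ and $H=\sigma\boxtimes\sigma$. Otherwise take $H$ as constructed above.

\emph{The supports of the $K^i$.} A local equation of $Y\setminus U$ acts injectively on $\cG$, and this persists after general reduction. So the support of $\cG$ in $T^*C'^N\times Y$ is the closure of its part over $U$. It lies in the image of the set of triples $(\zeta,y,z)$, where $(y,z)$ is in the closure of the graph of $h_p$ in $Y\times B_p$ and $\zeta\in S_z^N$. In particular
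\begin{equation}\label{eq:suppK}
\supp_pK^i\subset\bigcup_{z\in B_p}S_z^N.
\end{equation}
Let $O\subset T^*C'^N$ be the open complement of the union of the $S_z^N$ with $z\notin B_p^\circ$. By properness, the graph of $h_p$ is already closed over $B_p^\circ$. So over $O$ the sheaf $\cG$ is supported on $O\times h_p^{-1}(B_p^\circ)$, and its direct image can be computed through $h_p$. It follows that $\cS$ is proper over $O$, and that its image contains $O\cap\supp_pK^i$.

\emph{The module $K'$ does not detect a generic point of $Z$.} Suppose that it does. Let $z$ be a geometric generic point of $B_p$. Since $m=nl'$, there is an $l'$-full component $\Xi$ of $S_z^m$. By Lemma \ref{lem:supp}(b) there is a point $\zeta\in\supp_pK'$ whose projection is generic in $\Xi$ over $\overline{\kk(z)}$.

Let $z'$ be any point of $B_p$ with $\zeta\in S_{z'}^N$. By $(*)$, $S_z\subset S_{z'}$ and $z$ is algebraic over $\kk(z')$. So $z'$ is also generic in $B_p$, and $\overline{\kk(z')}=\overline{\kk(z)}$. The two curves then have the same number of components, and coincide as sets. In particular $\zeta\in O$.

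By Lemma \ref{lem:purity}, $\zeta$ lies on a component of $\supp_pK'$ of dimension greater than $N$. Over $O$, this component is the image of an irreducible closed subset $\Gamma$ of $\cS$. The set $\Gamma$ contains a point $(\zeta,z')$, so it dominates $B_p$. All components of its fibre over $z'$ thus have dimension greater than $N-k$, and a component through $\zeta$ projects onto $\Xi$. This contradicts Lemma \ref{lem:generic}.

Hence $H$ detects a generic point of $Z$. Since $\cJ(H)$ is constructible, its closure contains $Z$.

\emph{No larger subvariety is detected.} Let $W$ be a component of the closure of $\cJ(H)$ that contains $Z$. Then $H$ detects a generic point of $W$. Let $\sigma$ be a geometric generic point of a general reduction of $W$. By Lemma \ref{lem:supp}(b) and \eqref{eq:suppK}, every $m$-tuple of points of $S_\sigma$ lies on a curve $S_{z'}$ with $z'\in B_p$. By $(*)$, $h_p(\sigma)$ is algebraic over $\kk(z')$ for one such $z'$. So $\dim h_p(W\cap\Mirr)\leq\dim B_p=k$. Proposition \ref{prop:lower} and Lemma \ref{lem:supp}(a) now give
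\[
\dim W\leq2k(W)\leq2k=\dim Z.
\]
Therefore $W=Z$.
\end{proof}

\begin{thm}\label{thm:curve}
Let $Z\subset\cM$ be an irreducible bi-algebraic subset that meets $\Mirr$. Then $Z$ is Zariski closed in $\MDol$. The smooth locus of $Z\cap\Mirr$ is a totally geodesic hyperk\"ahler submanifold for the Hitchin metric.
\end{thm}

\begin{proof}
By Proposition \ref{prop:constructible}, the Euclidean closure of $\cJ(H)$ is algebraic in both $\MdR$ and $\MDol$. A homeomorphism of complex analytic spaces maps irreducible components onto irreducible components \cite[Lemma A.8]{GL83}. So the first assertion follows from Theorem \ref{thm:jump}.

On $\Mirr$ the Dolbeault and de Rham complex structures $I$ and $J$ anticommute and are parallel for the Hitchin metric \cite{Hit87}. The tangent spaces of $Z$ are invariant under both at the points that are smooth for both. These are dense, so by continuity the same holds on the whole smooth locus. The second fundamental form $\mathrm{II}$ is then complex bilinear for $I$ and for $J$. Computing $\mathrm{II}(Iv,Jw)$ in the two possible orders gives $IJ\,\mathrm{II}(v,w)=JI\,\mathrm{II}(v,w)$, so $\mathrm{II}=0$.
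\end{proof}

\section{The general case}\label{sec:general}

Direct sums, tensor products, pullbacks and extensions of structure group are algebraic in all three structures, and commute with the two correspondences \cite{Sim92,Sim94}. This allows a reduction to the case just treated.

\begin{thm}\label{thm:general}
For every connected smooth complex projective variety $X$ and every complex reductive group $G$, every bi-algebraic subset $Z$ of $\cM(X,G)$ is Zariski closed in $\MDol$.
\end{thm}

\begin{proof}
We may assume that $Z$ is irreducible. Suppose first that $G=\GL_n$. For a partition $n=n_1+\dots+n_s$ consider the direct sum map
\[
\Phi:\prod_i\cM(X,\GL_{n_i})\to\cM(X,\GL_n).
\]
For a suitable partition, $\Phi^{-1}(Z)$ has an irreducible component $\tilde Z$ that has dense image in $Z$ and contains a tuple of irreducible local systems. This component is bi-algebraic.

By the Lefschetz theorem there is a smooth curve $C\subset X^s\times\mathbb P^2$ of genus at least two whose fundamental group surjects onto $\pi_1(X)^s$. Put
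\[
\Psi(\sigma_1,\dots,\sigma_s)=(\sigma_1\boxtimes\dots\boxtimes\sigma_s)|_C.
\]
This map takes tuples of irreducible local systems to irreducible local systems. It is a closed embedding of Betti spaces, since every trace function of $\sigma_i$ is a constant multiple of a trace function of the image, and trace functions generate the coordinate rings. So $Z_C=\Psi(\tilde Z)$ is closed and bi-algebraic, and Theorem \ref{thm:curve} applies to it. Therefore
\begin{equation}\label{eq:recover}
Z=\overline{\Phi(\Psi^{-1}(Z_C))}
\end{equation}
is Zariski closed in $\MDol$.

For general $G$ choose an embedding $G\subset\GL_n$. The induced map of Betti spaces is finite \cite[Part II, \S9]{Sim94}. So the image of $Z$ is bi-algebraic, and $Z$ is an irreducible component of the preimage of that image. The preimage is Zariski closed in $\MDol$ by the first part. We conclude by \cite[Lemma A.8]{GL83}.
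\end{proof}

\begin{cor}\label{cor:galois}
Let $Z\subset\MdR(X,\GL_n)$ be bi-algebraic and let $\tau$ be a field automorphism of $\CC$. Then the conjugate $Z^\tau\subset\MdR(X^\tau,\GL_n)$ is bi-algebraic.
\end{cor}

\begin{proof}
On de Rham spaces the maps in \eqref{eq:recover} commute with $\tau$, so we may assume that we are in the situation of Theorem \ref{thm:jump}. The definition of a jump locus is algebraic, so $Z^\tau$ is a component of the closure of $\cJ(H^\tau)$. It remains to see that $\cJ(L)$ is Betti constructible for every semisimple holonomic $L$.

The de Rham functor is exact from holonomic modules to perverse sheaves. It commutes with proper direct images and with tensor product by flat bundles. Up to a shift of $j$, the number \eqref{eq:mult} is therefore the dimension of
\[
H^{-m}\Big(C^m,{}^{\mathfrak p}\mathcal H^jR\pr_*\big(\DR(L)\otimes(\sigma^\vee)^{\boxtimes N}\big)\Big).
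\]
Budur and Wang \cite{BW20} prove that a dimension obtained from a local system by tensor products, direct images and perverse cohomology is a constructible function of its monodromy.
\end{proof}

\appendix
\section{Homogeneous bundles on abelian varieties}\label{app}

Let $A$ be a polarized complex abelian variety of positive dimension. A coherent sheaf on $A$ is \emph{homogeneous} if it is isomorphic to all its translates. Equivalently, it is a vector bundle filtered by line bundles in $\hat A=\Pic^0(A)$; we say that these line bundles \emph{occur} in it. The Fourier--Mukai transform identifies homogeneous bundles with sheaves of finite length on $\hat A$ \cite{Muk81}. We normalize it so that the support is the set of line bundles that occur. Kernels, cokernels and extensions of homogeneous bundles are homogeneous. The following standard lemma is included for completeness.

\begin{lem}\label{lem:homog}
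Let $\cG$ be a coherent sheaf of rank $\rho$ on $A$.
\begin{enumerate}
\item[(a)] If $\cG$ is a quotient of a homogeneous bundle, then $\chi(\cG(j))\geq\rho\,\chi(\OO_A(j))$ for large $j$. If it is a subsheaf of one, the opposite inequality holds. In both cases equality of the polynomials implies that $\cG$ is homogeneous.
\item[(b)] A quotient of a homogeneous bundle has non-negative degree. If it is torsion-free of degree zero, it is homogeneous.
\end{enumerate}
\end{lem}

\begin{proof}
A quotient inherits a filtration whose graded pieces are quotients of line bundles in $\hat A$. Exactly $\rho$ of the pieces are line bundles, and the others are torsion. A subsheaf inherits a filtration with exactly $\rho$ non-zero pieces, each contained in a line bundle in $\hat A$. This proves (a) and the first assertion of (b).

Let $\cG\neq0$ be a torsion-free quotient of degree zero. The first non-zero step of its filtration is a line bundle $L\in\hat A$. The sheaf $\cG/L$ is again a quotient of a homogeneous bundle and has degree zero. Its torsion is supported in codimension at least two, since otherwise its torsion-free quotient would have negative degree. As $L$ is reflexive and $\cG$ is torsion-free, this torsion vanishes. We conclude by induction on the rank.
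\end{proof}

\end{document}
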